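\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\claim}[2]{\medskip\noindent(#1) {\em #2}\medskip}
\newcommand{\supp}{\operatorname{supp}}

\title{Polynomial bounds for chromatic number:\\ excluding a complete multipartite graph and an induced tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a forest. Scott, Seymour and Spirkl showed that graphs with no induced copy of $H$ and no $K_{t,t}$ subgraph have chromatic number at most polynomial in $t$. We prove the same with $K_{t,t}$ replaced by the complete $d$-partite graph with parts of size $t$, for any fixed $d$. This settles the conjecture of Nguyen, Scott and Seymour that every forest is ``multibounding'', a quantitative strengthening of the Gy\'arf\'as-Sumner conjecture.
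\end{abstract}

\section{Introduction}

A graph is {\em $H$-free} if none of its induced subgraphs is isomorphic to $H$. We write $\chi$ for chromatic number and $\omega$ for clique number. Gy\'arf\'as~\cite{gyarfas} and Sumner~\cite{sumner} proposed:

\begin{thm}\label{GS}
{\bf Conjecture:} For every forest $H$ and integer $\kappa$, the $H$-free graphs $G$ with $\omega(G)\le\kappa$ have bounded chromatic number.
\end{thm}

The published cases include trees of radius two~\cite{KP} and subdivided stars~\cite{scott}; see~\cite{survey} for others. For a general forest, Nguyen, Scott and Seymour~\cite{nearlinear} obtained the bound $|G|^{o(1)}$, and Bierbaumer and Buci\'c~\cite{BB} recently improved this to $(\log|G|)^{O(1)}$.

More is known if we exclude a biclique instead of a clique. Extending theorems of R\"odl and of Kierstead and Penrice~\cite{KP}, Scott, Seymour and Spirkl~\cite{poly1} proved:

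\begin{thm}\label{SSS}
For every forest $H$ there exists $c$ such that for all $t\ge1$, every $H$-free graph with no $K_{t,t}$ subgraph is $t^c$-degenerate.
\end{thm}

Can cliques and bicliques be treated together? Let $K_d(t)$ be the complete $d$-partite graph with parts of size $t$. A graph $H$ is {\em multibounding} if for each $d$ there is a polynomial $f$ such that, for all $t$, every $H$-free graph with no $K_d(t)$ subgraph has chromatic number at most $f(t)$. Scott and Seymour~\cite{poly5} showed that trees of radius two are multibounding. Nguyen, Scott and Seymour~\cite{poly8} did the same for paths, and conjectured that all forests are multibounding. We prove their conjecture:

\begin{thm}\label{main}
For every forest $H$ and integer $d\ge1$ there exists $c$ such that for all $t\ge1$, every $H$-free graph $G$ with no $K_d(t)$ subgraph satisfies $\chi(G)\le(2t)^c$.
\end{thm}

The proof does not give an explicit value of $c$. Since any $(\omega(G)+1)^s$ vertices include a stable set of size $s$, we deduce:

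\begin{thm}
For every forest $H$ and complete multipartite graph $J$, there is a polynomial $f$ such that $\chi(G)\le f(\omega(G))$ whenever $G$ is both $H$-free and $J$-free.
\end{thm}

For $d\ge3$ the graphs in \ref{main} may have arbitrarily large degeneracy. The following serves as a substitute.

\begin{thm}\label{cliques}
For every forest $H$ and integer $d\ge1$ there exists $c$ with the following property. If $t\ge2$, and $G$ is $H$-free with no $K_d(t)$ subgraph, then there is a digraph on $V(G)$ with maximum outdegree at most $t^c$, such that every clique of $G$ with more than $c$ vertices spans an arc.
\end{thm}

Thus $V(G)$ can be partitioned into $2t^c+1$ sets, each with clique number at most $c$. This reduces \ref{main} to its case $t=1$, which is \ref{GS}. Having no published proof of that case to quote, we prove it too. Sections 2--5 develop tools used for both steps; \ref{cliques} is proved in section 6, and \ref{GS} in sections 7 and 8.

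The starting point is the method of~\cite{poly1}: give each vertex a ``limb'', show that few vertices are ``bad'' for it, and join limbs at a vertex that is bad for none of them. We use it directly in \ref{local}, and in a weighted form in \ref{limb}. Several other ideas are borrowed. Minimax was combined with VC-dimension to find small dominating sets in~\cite{alon}. Section 3 is a relative of the splitter game~\cite{GKS}, and the covers of section 4 are akin to the sparse covers of~\cite{AP}. Lemma \ref{level} is modelled on the principle of algorithmic statistics that many descriptions yield a simpler one~\cite{VV}, and \ref{RK} on the antisymmetry of the Rudin--Keisler order. Separating cases according to whether small balls are complicated goes back to~\cite{scott}.

Graphs are finite and simple, and digraphs have no loops. $N_G(v)$ is the set of neighbours of $v$, and $N_G(X)$ is the union of these sets over $v\in X$. Two subgraphs are {\em anticomplete} if they are disjoint and no edge joins them. We often use that a digraph with maximum outdegree $k$ can be properly coloured with $2k+1$ colours.

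\section{Stable sets, sampling and limbs}

Fix $\zeta,h\ge2$ and $d\ge1$. Let $T_0$ be a one-vertex rooted tree, and let $T_1$ be an edge rooted at one end. For $r\ge1$, obtain $T_{r+1}$ from $\zeta$ disjoint copies of $T_r$ by adding a new root adjacent to their roots. Every forest is an induced subgraph of some such tree, so it suffices to exclude $T_h$. From now on $H$ is free to denote other graphs.

Each graph below comes with an integer $t\ge2$, inherited by its subgraphs. It is {\em good} if it is $T_h$-free and has no $K_d(t)$ subgraph. A quantity is {\em bounded} if it is at most a constant depending only on $\zeta,h,d$ and the constants in the current hypotheses. It is {\em small} if it is at most $t^c$ with $c$ bounded. A set is bounded or small if its cardinality is.

\begin{thm}\label{basic}
There is a constant $c$ such that the following hold in every good graph $G$.
\begin{itemize}
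\item[(a)] For all $m\ge1$, any $(mt)^c$ vertices include a stable set of size $m$.
\item[(b)] If $C\ne\emptyset$ is stable, there are at most $(|C|t)^c$ different sets $N_G(v)\cap C$.
\item[(c)] For each fixed $\delta>0$ there is a small $m$ with the following property. If a probability measure on $V(G)$ gives each vertex mass at most $1/m$, then $d$ independent samples form a $d$-clique with probability at most $\delta$.
\end{itemize}
\end{thm}
\Proof
We prove (a) by induction on $d$; if $d=1$ then $|G|<t$. Let $n\ge t$ be the bound for $d-1$. If the given vertices contain $K_{n,n}$, then one side of it contains no $K_{d-1}(t)$, and we apply the inductive hypothesis. Otherwise we apply \ref{SSS}.

For (b), choose one vertex for each nonempty set $N_G(v)\cap C$, and let $C'$ be a stable set of chosen vertices. Since $G[C\cup C']$ is bipartite and $T_h$-free, the neighbourhoods of the vertices of $C'$ have bounded VC-dimension on $C$. By the Sauer--Shelah lemma $|C'|\le(|C|+1)^{O(1)}$, and (b) follows from (a).

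For (c) we first show the following, by induction on $e$. For each fixed $\delta>0$ there is a small $n$ such that if $C_1,\ldots,C_e$ are disjoint stable sets of size at least $n$, and at least a $\delta$ fraction of their transversals are cliques, then they have $t$-subsets that are pairwise complete. This is clear for $e=1$. For $e>1$, shrink $C_1,\ldots,C_{e-1}$ to a suitable small size without decreasing the fraction. At least $\delta|C_e|/2$ vertices of $C_e$ extend at least a $\delta/2$ fraction of the transversals of $C_1,\ldots,C_{e-1}$ to cliques. By (b), some $t$ of them have the same neighbours in these sets, and we apply the inductive hypothesis to those neighbours.

Let $n$ be the number obtained for $d$ and $\delta/2$. By (a), every set of vertices can be partitioned into stable $n$-sets and a small remainder. So for some small $N$, at most a $3\delta/4$ fraction of the $d$-subsets of any $N$-set are cliques. If $m\ge4N^2/\delta$, then $N$ independent samples are distinct with probability at least $1-\delta/4$. This proves \ref{basic}.~\bbox

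A relation between two finite sets is {\em simple} if, for some small $s$ and all $n\ge2$, the elements of either side have at most $n^s$ different traces on any $n$ elements of the other. By \ref{basic}(a),(b), a set shattered by neighbourhoods in a good graph is small, and so adjacency is simple. Comparison in a linear order is simple, and so is membership in small lists. Simplicity is preserved by bounded Boolean combinations, and by composition with functions.

It is also preserved by thresholds. Suppose that $R\subseteq A\times B$ is simple, and each $x$ has a nonnegative weighting $\sigma_x$ of $A$ with small support. Then the relation ``$\sigma_x(\{a:(a,b)\in R\})\ge\theta$'' between $x$ and $b$ is simple. Indeed, the trace of $b$ on $n$ elements $x$ is determined by its trace on the union of their supports. The trace of $x$ on $n$ elements $b$ is determined by the traces of the members of $\supp\sigma_x$ and a halfspace in small dimension. The relations to which we apply the next result are all simple for these reasons. It is the theorem of Vapnik and Chervonenkis~\cite{VC}, in our terminology.

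\begin{thm}\label{sample}
Let $R\subseteq A\times B$ be simple, and fix $\varepsilon>0$. For every probability measure on $A$ there is one with small support that agrees with it, to within $\varepsilon$, on each set $\{a:(a,b)\in R\}$.
\end{thm}

Weightings are always nonnegative. A weighting is {\em $c$-light} if its total weight is at most $c$ and its support has size at most $t^c$; it is {\em light} if $c$ is bounded. A weighting of a family of sets {\em covers} $v$ if the sets containing $v$ have total weight at least one. By \ref{sample}, when membership is simple, any weighting of bounded total weight can be replaced by a light one that covers at least the same points. For a weighting $\sigma$ of $V(G)$ we define
$$N_G(\sigma)=\{v\in V(G):\sigma(N_G(v))\ge1\}.$$

\begin{thm}\label{limb}
Let $G$ be good, and let $1\le r\le h$. Let $\mathcal L$ be a set of induced copies of $T_r$ in $G$, no $\zeta$ of them pairwise anticomplete. Then there are a small set $Y$ and a light weighting $\sigma$ of $V(G)$, such that every member of $\mathcal L$ disjoint from $Y$ has a non-root vertex in $N_G(\sigma)$. Consequently there is a small set $B$ such that every member of $\mathcal L$ has a non-root vertex in $N_G(B)$.
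\end{thm}
\Proof
Write $L\to L'$ if some non-root vertex of $L'$ has a neighbour in $L$. Let $R$ be the Ramsey number for a $d$-clique or a stable $\zeta$-set. Take a probability measure on $\mathcal L$ under which each vertex is used with probability at most $1/m$, where $m$ is small but sufficiently large. By \ref{basic}(c), with probability at least $1/2$, $R$ independent samples are disjoint and their roots include no $d$-clique. Then $\zeta$ of them have pairwise nonadjacent roots, and so $L\to L'$ for some two of them. Thus two independent samples satisfy $L\to L'$ with probability at least $\varepsilon=1/(2R^2)$.

Hence for every random $L'\in\mathcal L$, either some $L$ has $\Pr(L\to L')\ge\varepsilon$, or some vertex $v$ has $\Pr(v\in V(L'))\ge1/m$. By the minimax theorem there is a probability measure $p$ on $\mathcal L\cup V(G)$ such that
$$\varepsilon^{-1}p(\{L:L\to L'\})+m\,p(V(L'))\ge1$$
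for all $L'\in\mathcal L$. Let $Y=\{v:p(v)\ge1/(2m|T_r|)\}$. If $L'$ is disjoint from $Y$, then some non-root vertex of $L'$ has neighbours in members $L$ of total mass at least $\varepsilon/(2|T_r|)$. So we may take $\sigma(v)=2|T_r|\varepsilon^{-1}p(\{L:v\in V(L)\})$, made light by \ref{sample}. For $B$, take $Y\cup\supp\sigma$ and one neighbour of each non-isolated vertex in $Y$. This proves \ref{limb}.~\bbox

\section{Trapping}

A {\em gauge} on a set $V$ is an increasing function $\phi$ from subsets of $V$ to $\mathbb N\cup\{\infty\}$, with $\phi(\emptyset)=0$, that has the following property. For each $c$ there exists $c'$ such that, whenever $Z$ is covered by a $c$-light weighting of sets with $\phi\le c$, we have $\phi(Z)\le c'$. The function $c\mapsto c'$ counts among our constants. In particular, $\phi$ is bounded on a bounded union of sets on which it is bounded.

Let $H$ be a subgraph of $G$, with $N_H(z)=\emptyset$ for $z\notin V(H)$. A set $Z\subseteq V(G)$ is {\em $(0,c)$-trapped} for $(G,H)$ if $|Z|\le t^c$. For $s\ge1$, it is {\em $(s,c)$-trapped} if there are a set $Y$ with $|Y|\le t^c$ and a $c$-light weighting $\sigma$ of $V(G)$ such that
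$$N_H(z)\setminus N_G(\sigma)\text{ is $(s-1,c)$-trapped for every }z\in Z\setminus Y.$$
This property survives if we shrink $Z$ or $H$, or enlarge $c$ or $G$. Let $\phi_s(Z)$ be the least $c$ for which it holds.

\begin{thm}
For each fixed $s$, $\phi_s$ is a gauge.
\end{thm}
\Proof
This is clear for $s=0$, and we use induction. Let $Z$ be covered by a light weighting $w$ of $(s,c)$-trapped sets $Z_x$, with witnesses $Y_x,\sigma_x$. Put $Y=\bigcup Y_x$ and $\sigma=2\sum w(x)\sigma_x$. A vertex outside $N_G(\sigma)$ lies in $N_G(\sigma_x)$ for indices $x$ of total weight less than $1/2$. Hence for $z\in Z\setminus Y$, the set $N_H(z)\setminus N_G(\sigma)$ is covered by the sets $N_H(z)\setminus N_G(\sigma_x)$ with $z\in Z_x$, weighted by $2w$. The result follows from the inductive hypothesis.~\bbox

\begin{thm}\label{game}
If $G$ is good, then $V(G)$ is $(h,c)$-trapped for $(G,G)$, with $c$ bounded.
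\end{thm}
\Proof
It suffices to prove the following for $1\le s\le h$.

\claim{1}{For each $b$ there exists $c$ with the following property. If $Z$ is not $(s,c)$-trapped, $|Y|\le t^b$, and $\sigma$ is $b$-light, then there is an induced copy of $T_s$ with root in $Z$, disjoint from $Y$, with no non-root vertex in $N_G(\sigma)$.}

\noindent
Take $c\ge b$, and choose $z\in Z\setminus Y$ such that $Z'=N_G(z)\setminus N_G(\sigma)$ is not $(s-1,c)$-trapped. If $s=1$, take an edge from $z$ to $Z'\setminus Y$. If $s>1$, let $\mathcal L$ consist of the induced copies of $T_{s-1}$ with root in $Z'$, disjoint from $Y$, with no non-root vertex in $N_G(\sigma)\cup N_G(z)$. If $\zeta$ of them are pairwise anticomplete, then none of these contains $z$, since $z$ is adjacent to all their roots; and adding $z$ gives the required tree. Otherwise \ref{limb} provides $Y',\sigma'$. For large $c$ this contradicts the inductive hypothesis, applied to $Z'$, $Y\cup Y'$, and $\sigma+\sigma'$ with an extra unit of weight on $z$. This proves (1), and hence \ref{game}.~\bbox

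\section{Covering the edges}

We need two lemmas about set systems. Families may have repeated members.

\begin{thm}\label{level}
Let $\mathcal F$ be a finite family of subsets of $V$, and let $m\ge1$. Suppose that each $v\in V$ has a set $S(v)$ of at most $m$ members of $\mathcal F$, and that at most $m$ members are declared to be ``derived from'' each member. Then there is a function $\ell:\mathcal F\to\mathbb N$ such that
\begin{itemize}
\item $\ell(F')\ge\ell(F)-1$ whenever $F'$ is derived from $F$; and
\item for all $v$ and $e$, at most $8m^3$ unconsumed members $F$ with $\ell(F)=e$ contain $v$.
\end{itemize}
Here $F$ is {\em consumed} if some $q\in F$ satisfies $\ell(A)\ge\ell(F)+2$ for all $A\in S(q)$.
\end{thm}
\Proof
Subject to the first bullet, choose $\ell$ to minimize the sum of $(2m)^{\ell(F)}$ over the unconsumed members $F$. Given $v,e$, raise $\ell(F)$ to $e+2-g$, if it is less than that, for each $F$ that can be reached from $S(v)$ by $g$ derivations and no fewer. The first bullet still holds. The raised members now contribute at most $\sum_{g\ge0}m^{g+1}(2m)^{e+2-g}=8m^3(2m)^e$. Among the others, consumed members remain consumed, and those with $\ell(F)=e$ that contain $v$ become consumed. Minimality gives the second bullet. This proves \ref{level}.~\bbox

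\begin{thm}\label{basis}
Let $\phi$ be a gauge on a finite set $V$, and let $\mathcal F$ be a finite family of subsets of $V$ for which membership is simple. Suppose that each $v\in V$ has a light weighting of $\mathcal F$ that covers each member containing $v$, apart from a set with $\phi$ bounded. Then each $v$ has a small list $L(v)$ of members containing it, and each $F$ has a light weighting $M_F$ of $\mathcal F$, such that $\phi(\{v\in F:M_F(L(v))<1\})$ is bounded.
\end{thm}
\Proof
After rescaling, there are a fixed $\varepsilon>0$ and probability measures $\sigma_v$ on $\mathcal F$, with small supports, with the following property. Say that $v$ {\em sees} $z$ if $\sigma_v(\{A:z\in A\})\ge\varepsilon$. Then for $v\in F$, the set $E(v,F)$ of points of $F$ not seen by $v$ has $\phi$ bounded.

A {\em token} is either a member $A$ of $\mathcal F$, which {\em serves} those $v$ with $A\in L(v)$, or a set with $\phi$ bounded, which serves its elements. We maintain small lists $L(v)$, and for each $F$ a light weighting of tokens. These are empty at first, and only increase. A pair $(F,v)$ with $v\in F$ is {\em settled} if the tokens of $F$ that serve $v$ have weight at least one. It suffices to settle all pairs, for then we can take $M_F$ to be twice the weighting of the tokens of the first kind.

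We work in stages. Stage $i$ will produce:
\begin{itemize}
\item a probability measure $\mu_{i,F}$ on $F$ with small support, for each $F$ in an unsettled pair;
\item a set of {\em $i$-eligible} pairs, all other pairs being settled by the end of the stage;
\item a function $\ell_i$ as in \ref{level}, where $S(v)=\supp\sigma_v$, and the members derived from $F$ are those in $S(q)$ for some $q\in\supp\mu_{i,F}$.
\end{itemize}
For each $v$ in an $i$-eligible pair, choose such a pair $(F_i(v),v)$ with $m_i(v)=\ell_i(F_i(v))$ maximum. Add to $L(v)$ the unconsumed members containing $v$ on which $\ell_i$ equals $m_i(v)$ or $m_i(v)-1$. Let $\Delta_i(v)$ be the set of $A\in S(v)$ with $\mu_{i,F_i(v)}(A)\ge\delta_i\varepsilon^2/8$, where $\delta_i>0$ is a constant chosen at stage $i$.

Now we describe stage $j$. The points in unsettled pairs have all these data for each $i<j$. Put $\eta=\varepsilon^2/(2j)$, and for such points $u,v$ define
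$$\Omega(v)=\bigcup_{i<j}\Delta_i(v)\times\Delta_i(v),\qquad
I(u,v)=\{i<j:\sigma_u(\{A\in\Delta_i(u):v\in A\})\ge\eta\}.$$
The {\em pattern} of $(u,v)$ records whether $u$ sees $v$, whether $v$ sees $u$, the sets $I(u,v)$ and $I(v,u)$, and the indices $i$ with $m_i(u)\ge m_i(v)$.

\claim{1}{If $(u,v)$ and $(v,u')$ have the same pattern, then either
\begin{itemize}
\item[(a)] one of $u,u'$ does not see $v$; or
\item[(b)] there exist $y\in\{u,u'\}$ and $i\in I(y,v)$ with $m_i(y)\ge m_i(v)$; or
\item[(c)] the pairs $(A,A')\notin\Omega(v)$ with $u\in A$ and $u'\in A'$ have $(\sigma_v\times\sigma_v)$-measure at least $\varepsilon^2/2$.
\end{itemize}}

\noindent
Suppose that (a) fails; then $v$ sees both $u$ and $u'$. Let $I=I(u,v)=I(v,u')$ and $I'=I(v,u)=I(u',v)$. If $i\in I\cap I'$ then (b) holds, because either $m_i(u)\ge m_i(v)$ or $m_i(v)<m_i(u')$. So let $I\cap I'=\emptyset$. The pairs $(A,A')$ with $u\in A$ and $u'\in A'$ have measure at least $\varepsilon^2$, and for each $i$, those in $\Delta_i(v)\times\Delta_i(v)$ have measure less than $\eta$. This proves (1).

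\medskip
Fix $F$, and let $F^-$ be the set of $v$ with $(F,v)$ unsettled. By Ramsey's theorem, every sequence in $F^-$ of a suitable bounded length has three terms $u,v,u'$ as in (1). So three independent samples from any measure on $F^-$ are as in (1) with probability bounded away from zero. By minimax and \ref{sample}, there are a constant $\delta_j>0$ and a random pair $(u,u')$ of points of $F^-$, with small support, such that for every $v\in F^-$ the hypothesis of (1) holds with probability at least $3\delta_j$. Let $\mu_{j,F}$ be the average of the laws of $u$ and $u'$. For $v\in F^-$, declare $(F,v)$ to be $j$-eligible if (c) holds with probability at least $\delta_j$.

\claim{2}{The pairs that are not $j$-eligible can be settled.}

\noindent
Choose $y$ from $\mu_{j,F}$, and take the token $E(y,F)$. If $j>1$, also choose $i<j$ uniformly, $A$ from $\sigma_y$, $q$ from $\mu_{i,F_i(y)}$, and $A'$ from $\sigma_q$. Take the token $A'$, the token $E(q,A)$ if $q\in A$, and all the current tokens of $A'$ with their weights. If $A'$ is consumed for $\ell_i$, by a point $q'$ say, choose $A^*$ from $\sigma_{q'}$, and also take $E(q',A')$ and the current tokens of $A^*$. The expectation of this weighting of tokens is light. We claim that the expected weight serving $v$ is bounded away from zero for every ineligible $v\in F^-$. It then suffices to give $F$ a bounded multiple of this expectation.

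The claim is clear if (a) has probability at least $\delta_j$. Otherwise (b) does. Then with probability bounded away from zero we have $m_i(y)\ge m_i(v)$, $v\in A\in\Delta_i(y)$ and $q\in A$. Given this, either $E(q,A)$ serves $v$, or $v\in A'$ with probability at least $\varepsilon$. Suppose that $v\in A'$. Since $A'$ is derived from $F_i(y)$, we have $\ell_i(A')\ge m_i(v)-1$. If $\ell_i(A')>m_i(v)$, then $(A',v)$ is not $i$-eligible, and so is settled. If not, and $A'$ is unconsumed, then $A'\in L(v)$. Finally, if $A'$ is consumed, then either $E(q',A')$ serves $v$, or $v\in A^*$ with probability at least $\varepsilon$. In the latter event $(A^*,v)$ is settled, since $\ell_i(A^*)>m_i(v)$. This proves (2).

\medskip
It remains to bound the number of stages. Let $v$ be in a $j$-eligible pair, let $F=F_j(v)$, and condition on (c). By averaging, the pairs $(A,A')\notin\Omega(v)$ with $\Pr(u\in A,\ u'\in A')\ge\varepsilon^2/4$ have measure at least $\varepsilon^2/4$. All these pairs belong to $\Delta_j(v)\times\Delta_j(v)$. Thus the measure of $\Omega(v)$ grows by at least $\varepsilon^2/4$ at each stage, and after at most $4/\varepsilon^2+1$ stages no pair is eligible. This proves \ref{basis}.~\bbox

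\begin{thm}\label{cover}
There is a constant $D_0\ge h$ such that every good graph $G$ has a family of sets of vertices, called {\em clusters}, with the following properties:
\begin{itemize}
\item any two vertices in a cluster have $G$-distance at most $D_0$;
\item every vertex is in a small, nonzero number of clusters;
\item the ends of every edge are in a common cluster; and
\item every clique $Q$ has at least $(|Q|-1)/D_0$ vertices in a common cluster.
\end{itemize}
\end{thm}
\Proof
We maintain for each vertex $v$ a small list $L(v)$ of labels, and a light weighting $\xi_v$ of $L(v)$. The cluster of a label is the set of vertices whose lists contain it, and clusters will always have bounded diameter in $G$. Initially $L(v)=\{v\}$ and $\xi_v(v)=1$. An edge $uv$ is {\em done} if $\xi_u(L(v))\ge1$ or $\xi_v(L(u))\ge1$. Let $H$ be the spanning subgraph formed by the edges not yet done.

Define $\phi_s$ using $(G,G)$. We arrange that $\phi_s(N_H(v))$ is bounded for all $v$, for $s=h,h-1,\ldots,0$ in turn. For $s=h$ this is \ref{game}. Suppose that it holds for some $s\ge1$, with witnesses $Y_v,\sigma_v$. By adding $Y_v\cap N_H(v)$ to $L(v)$, we may assume that $\phi_{s-1}(N_G(w)\setminus N_G(\sigma_v))$ is bounded for all $w\in N_H(v)$.

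Let $\phi(Z)$ be the least $c$ for which there are a set $\Lambda$ of at most $t^c$ labels, and a $c$-light weighting $\xi$ of labels, such that
$$\phi_{s-1}\big(\{z\in Z:c\,\xi_z(\Lambda)<1\text{ and }\xi(L(z))<1\}\big)\le c.$$
This is a gauge: for a light cover, take the union of the sets $\Lambda$ and twice the weighted sum of the weightings $\xi$.

We apply \ref{basis} to $\phi$ and the sets $N_H(w)$. For a vertex $v$, give $N_H(u)$ the weight $2\sigma_v(u)$. If $z\in N_G(\sigma_v)$ is not covered, then done edges join $z$ to vertices of $\sigma_v$-weight more than $1/2$. Hence $\xi_z(\Lambda)\ge1$ or $\xi(L(z))\ge1$, where $\Lambda$ is the union of the lists of the vertices in $\supp\sigma_v$, and $\xi=2\sum_u\sigma_v(u)\xi_u$. So the hypothesis of \ref{basis} holds.

Regard the sets $N_H(w)$ as new labels, and add the lists given by \ref{basis} to our lists. For each $w$, let $F=N_H(w)$, and let $c,\Lambda,\xi$ witness the conclusion of \ref{basis} for $F$; we may use the same $c\ge1$ for all $w$. Discard from $\Lambda$, $\xi$ and $M_F$ the labels whose clusters contain no neighbour of $w$. Add their remaining labels to $L(w)$, and replace $\xi_w$ by $c\xi_w+\xi+M_F$. Doing this for all $w$ simultaneously increases diameters by at most two, and makes $\phi_{s-1}(N_H(w))$ bounded for the new graph $H$.

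When $s=0$, the degrees in $H$ are small, and we add $N_H(v)$ to $L(v)$. Now every edge is done, and so lies in a cluster. In a clique $Q$, some $u$ satisfies $\xi_u(L(v))\ge1$ for at least $(|Q|-1)/2$ vertices $v\in Q$. The last bullet follows since $\xi_u$ has bounded total weight. This proves \ref{cover}.~\bbox

\section{Producing a metric}

Let $\gamma(G)$ be the least integer $c\ge1$ for which a digraph as in \ref{cliques} exists. For a set $X$ of vertices we write $\gamma(X)$ for $\gamma(G[X])$. We work in two settings at once:
\begin{itemize}
\item in the first, the graphs are all good graphs, and $p=\gamma$;
\item in the second, $t=2$ and $d=\kappa+1$, the graphs are the $T_h$-free graphs with clique number at most $\kappa$, and $p=\chi$.
\end{itemize}
In each, the goal is to bound $p$. Clearly $p$ does not increase on taking subgraphs, and is bounded on a bounded union of vertex sets on which it is bounded. Moreover:

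\begin{thm}\label{indep}
Let $J$ be a digraph on $V(G)$ with small outdegrees. If $p$ is bounded on the sets that span no arc of $J$, then $p(G)$ is bounded.
\end{thm}
\Proof
For $\chi$, colour $J$. For $\gamma$, let $c$ be the bound, let $q=c+1$, and let $\Delta\ge1$ bound the outdegrees. Select each vertex independently with probability $\pi=1/(2q\Delta)$. Let $X$ be the set of selected vertices with no selected out-neighbour, and let $J_X$ witness that $\gamma(X)\le c$. A $q$-clique spanning no arc of $J$ lies in $X$ with probability at least $\pi^q/2$. Add to $J$ every arc that belongs to $J_X$ with probability at least $\pi^q/(2q^2)$. The outdegrees remain small, and now every $q$-clique spans an arc. This proves \ref{indep}.~\bbox

A {\em sequence} means an infinite sequence of graphs of the current setting, each with its value of $t$, along which $p$ tends to infinity. We denote a sequence and a typical term of it by the same letter. Constructions are made in every term, and ``bounded'' and ``small'' now mean uniformly over all terms.

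A subgraph $H$ of $G$ is {\em $D$-faithful} if any two $G$-adjacent vertices at $H$-distance at most $D$ are $H$-adjacent. This relation is transitive, and holds for induced subgraphs. We always take $D\ge3D_0$, so an induced copy of $T_r$ in $H$ with $r\le h$ is also induced in $G$. A {\em $D$-part} of a sequence $G$ is a sequence obtained by taking $D$-faithful subgraphs of infinitely many of its terms. {\em Induced parts} are defined similarly. Note that $p$ must tend to infinity along a part.

We say that $G$ {\em $s$-traps} its part $H$ if, for some constant $c$, all the sets $N_H(v)$ are $(s,c)$-trapped for $(G,H)$. Let $\mathrm P(s)$ be the statement:
\begin{center}
for every $D$, every sequence $s$-traps one of its $D$-parts.
\end{center}
By \ref{game}, $\mathrm P(h)$ holds. Graphs with small degrees have $p$ bounded, so $\mathrm P(0)$ implies that there are no sequences at all. Our task is therefore to deduce $\mathrm P(s-1)$ from $\mathrm P(s)$. The next result describes a failure of $\mathrm P(s-1)$. Metrics may take the value $\infty$.

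\begin{thm}\label{metric}
Suppose that $\mathrm P(s)$ holds, where $s\ge1$, and that the sequence $G$ does not $(s-1)$-trap any of its $D$-parts. Then there are a $D$-part $H$ of $G$, a metric $\rho$ on $V(H)$, a gauge $\psi$ and a constant $r$, such that:
\begin{itemize}
\item[(i)] for each $y$, any two vertices of $N_H(y)\cup\{y\}$ have $\rho$-distance at most $r$ or more than $Dr$, and the equivalence relation $\rho\le r$ has a bounded number of classes on $N_H(y)$;
\item[(ii)] for each $X\subseteq V(H)$ of $\rho$-diameter at most $D_0r$, there is a light weighting $W$ of $V(G)$ such that $\psi(N_H(x)\setminus N_G(W))$ is bounded for all $x\in X$;
\item[(iii)] there is no $D$-part $H'$ of $H$ such that $\psi(N_{H'}(x))$ is bounded for all $x$.
\end{itemize}
\end{thm}
\Proof
In this proof ``part'' means $D$-part.

\claim{1}{There are a part $G_0$ of $G$ and a constant $k$, such that every part of $G_0$ $s$-traps one of its own parts with constant $k$.}

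\noindent
Otherwise there are parts $G^1,G^2,\ldots$, each a part of its predecessor, such that $G^c$ does not $s$-trap any part with constant $c$. For each $c$ choose a term of $G^c$ with $p\ge c$, with increasing indices. By $\mathrm P(s)$, this diagonal sequence $s$-traps a part, with some constant $c$. After finitely many terms are removed, that part is a part of $G^c$, a contradiction. This proves (1).

\medskip
For a subgraph $H$ of $G$, let $\phi^H$ be the gauge $\phi_{s-1}$ for $(G,H)$. Let $F$ be a part of $G_0$. A part $F'$ of $F$ {\em follows} $F$ if each $v\in V(F')$ has a $k$-light weighting $\sigma_v$ of $V(F)$ such that
$$\phi^{F'}(N_{F'}(x)\setminus N_F(\sigma_v))\le k\quad\text{for all }x\in N_{F'}(v).$$
Such an $F'$ always exists: apply (1), and use \ref{indep} to ensure that no $v$ has a neighbour in its exceptional set $Y$.

Consider families of gauges $\psi^H$ on $V(G)$, indexed by the subgraphs $H$ and increasing with $H$, such that $\psi^H$ is bounded wherever $\phi^H$ is. Such a family is {\em alive on $F$} if $F$ has no part $H$ with all $\psi^H(N_H(x))$ bounded. By hypothesis, $\phi$ is alive on $G_0$.

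\claim{2}{Let $\psi$ be alive on a part $F$ of $G_0$. Then there are a part $H$ of $F$ and a family $\hat\psi$ alive on $H$, bounded wherever $\psi$ is, with the following property. For every light weighting $W$ of $V(H)$ there is a light weighting $W'$ of $V(F)$ such that, for each $x\in V(H)$, the gauge $\hat\psi^H$ is bounded on one of $N_H(x)\cap N_H(W)$ and $N_H(x)\setminus N_F(W')$.}

\noindent
Let $F'$ follow $F$ with weightings $\sigma'_v$, and let $F''$ follow $F'$ with weightings $\sigma_y$. Put $\sigma_y=0$ for $y\notin V(F'')$. We suppress the superscripts on gauges. For a weighting $\nu$ of $V(F')$, say that $\nu$ {\em anchors} the vertices in $N_{F'}(\nu)$, and let $a_\nu(y)=\sigma_y(N_{F'}(\nu))$. For an integer $m$, let $\psi_m(Z)$ be the least $c$ such that
$$\psi(\{y\in Z:a_\nu(y)<m/24\})\le c$$
for some $c$-light $\nu$.

If $Z$ is covered by a light weighting $w$ of sets with $\psi_m$ bounded, then $\psi_{m-1}(Z)$ is bounded. To see this, let $\nu_x$ be the witnesses, and put $\nu=48k\sum w(x)\nu_x$. Outside a set with $\psi$ bounded, each $y\in Z$ has $a_{\nu_x}(y)\ge m/24$ for indices $x$ of weight at least $1/2$. A vertex not anchored by $\nu$ is anchored by $\nu_x$ for indices of weight less than $1/(48k)$. Since $\sigma_y$ has total weight at most $k$, averaging gives $a_\nu(y)\ge(m-1)/24$.

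Now $\psi_0=0$, and $\psi_m=\psi$ for $m>24k$. So there is a largest $m$ such that some part $H$ of $F''$ has all $\psi^H_m(N_H(x))$ bounded. Fix this $m$ and $H$. Let $\hat\psi(Z)$ be the least $c$ such that $Z$ is covered by a $c$-light weighting of sets with $\psi_{m+2}\le c$. This is a gauge, and it is alive on $H$ by the previous paragraph and the maximality of $m$.

Given $W$, the previous paragraph also shows that $\psi_{m-1}(N_H(W))$ is bounded, with witness $\nu$ say. Put $W'=2\sum_v\nu(v)\sigma'_v$. If $\nu$ anchors $u$, then $N_{F'}(u)\setminus N_F(W')$ is covered by the sets $N_{F'}(u)\setminus N_F(\sigma'_v)$ for $v\in N_{F'}(u)$, weighted by $2\nu$. So $\psi$ is bounded on it.

Let $x\in V(H)$ and $Z=N_H(x)\setminus N_F(W')$. For $y\in N_H(x)$, let $E_y$ be the set of $z\in Z$ whose unanchored $F'$-neighbours have $\sigma_y$-weight less than $1/2$. Each $z\in E_y$ either lies outside $N_{F'}(\sigma_y)$, or has anchored $F'$-neighbours of weight at least $1/2$. Hence $\psi(E_y)$ is bounded. By minimax, either the sets $E_y$ cover $Z$ with total weight at most two, or there is a probability measure $\mu$ on $Z$ with $\mu(E_y)\le1/2$ for all $y$. In the first case $\psi(Z)$ is bounded, by \ref{sample}.

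In the second case, for each $y\in N_H(x)$, the sum of $\sigma_y(u)\mu(N_{F'}(u))$ over unanchored $u$ is at least $1/4$. So the unanchored $u$ with $\mu(N_{F'}(u))\ge1/(8k)$ have $\sigma_y$-weight at least $1/8$. By \ref{sample}, a single light weighting $\nu'$ anchors all these vertices. Thus $a_{\nu+\nu'}(y)\ge a_\nu(y)+3/24$ for all $y\in N_H(x)$, and $\psi_{m+2}(N_H(x)\cap N_H(W))$ is bounded. This proves (2).

\medskip
Let $b_0=0$ and $b_{i+1}=D(b_i+4)+4$, and put $R=D_0b_{(2k+1)^2}$. Apply (2) $R$ times in succession, starting from $G_0$ and $\phi$, to obtain parts $G_1,\ldots,G_R$. Let $H$ follow $G_R$ with weightings $\sigma_y$, and let $\psi$ be the gauge indexed by $H$ in the last family. Then (iii) holds.

Let $C$ be a sufficiently large constant. Define a graph $\Gamma$ on $V(G_R)$ by joining $x,x'$ when $\psi(N_{G_R}(x)\cap N_{G_R}(x'))>C$, and let $\rho$ be distance in $\Gamma$.

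To prove (ii), fix $x_0$, and let $W_0$ put unit weight on $x_0$. From (2) we obtain successive light weightings $W_i$ of $V(G_{R-i})$ for $1\le i\le R$, with bounds independent of $C$. We claim that $\psi(N_{G_R}(x)\setminus N_{G_{R-i}}(W_i))$ is bounded independently of $C$ whenever $\rho(x_0,x)=i$. This is trivial for $i=0$. Suppose that it holds for $x$, and let $x'$ be a $\Gamma$-neighbour of $x$. As $C$ is large, $\psi(N_{G_R}(x')\cap N_{G_{R-i}}(W_i))$ exceeds the bound in the first outcome of (2), and so the second outcome holds for $x'$. The claim follows. Hence $\sum W_i$ satisfies (ii) for every set that contains $x_0$ and has $\rho$-diameter at most $R$.

To prove (i), let $x\in N_H(y)$, and suppose that the vertices $u$ with $\rho(x,u)\le1$ have $\sigma_y$-weight less than $1/2$. Then $N_H(x)\cap N_{G_R}(\sigma_y)$ is covered by sets with $\psi\le C$, weighted by $2\sigma_y$, and so $\psi(N_H(x))$ is bounded. By (iii), $p$ is bounded on the set of all such $x$; delete them.

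Now among any $2k+1$ neighbours of $y$, two have $\rho$-distance at most two. So $N_H(y)\cup\{y\}$ lies within distance two of at most $2k+1$ centres. For some $i<(2k+1)^2$, no distance between two centres lies in the interval $(b_i,b_{i+1}]$. Pass to an induced part in which $i$ is the same for all $y$, and put $r=b_i+4$. Then (i) holds, and $D_0r\le R$. This proves \ref{metric}.~\bbox

In this situation we call an edge of $H$ {\em short} if its ends have $\rho$-distance at most $r$. Let $H^\circ$ be the spanning subgraph formed by the short edges. By (i), it is $D$-faithful in $H$.

\section{Breaking the cliques}

This section is in the first setting. We prove \ref{cliques} by induction on $d$. The case $d=1$ is trivial, so let $d\ge2$, and assume that $\gamma\le c_0$ for $T_h$-free graphs with no $K_{d-1}(t)$ subgraph. In a good graph, this bound applies to the common neighbourhood of any $t$ vertices. The method of~\cite{poly1} lets us reduce $t$ vertices to one.

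\begin{thm}\label{local}
Every sequence has an induced part in which $\gamma$ is bounded on all neighbourhoods.
\end{thm}
\Proof
Suppose that $G$ is a counterexample. Then:

\claim{1}{For each $c$ there exists $c'$ such that every $X\subseteq V(G)$ with $\gamma(X)>c'$ contains a vertex $v$ with $\gamma(N_G(v)\cap X)>c$.}

\noindent
Say that $v$ is {\em $(r,b,c)$-robust} if there is a set $B$ with $|B|\le t^c$ that has the following property. Whenever $|U|\le b$, $U\cap B=\emptyset$ and $|Y|\le t^b$, there is an induced copy of $T_r$ with root $v$ whose other vertices avoid $Y\cup N_G(U)$.

We show by induction on $r\le h$ that for each $b$ there exists $c$ such that $\gamma$ is bounded on the set of vertices that are not $(r,b,c)$-robust. This is trivial for $r=0$, and for $r=h$ it is a contradiction. Assume it for $r$, and let $b$ be given. For $i=\zeta,\ldots,1$ in turn, choose $b_i$ much larger than $b$, $|T_h|$ and all $c_j$ with $j>i$, and let $c_i$ correspond to $r,b_i$. Let $X$ be the set of vertices $y$ that are $(r,b_i,c_i)$-robust for every $i$, with witnesses $B_i(y)$. Put $B(y)=\bigcup_iB_i(y)$, and choose a constant $a$ with $|B(y)|\le t^a$.

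\claim{2}{There are constants $c,c^*$ with the following property. If $Z\subseteq N_G(v)\cap X$, $\gamma(Z)>c^*$, and $v\notin B(y)$ for all $y\in Z$, then $v$ is $(r+1,b,c)$-robust.}

\noindent
For $|U|\le b$, let $Z_U$ be the set of $y\in Z\setminus N_G(U)$ with $B(y)\cap U=\emptyset$. Call $U$ {\em bad} if $|Z_U|\le t^{a'}$, where $a'$ is a sufficiently large constant.

Suppose that $U$ is not bad, and let $|Y|\le t^b$. By colouring the digraph defined by $B$, and using \ref{basic}(a), we find pairwise nonadjacent $y_1,\ldots,y_\zeta\in Z_U\setminus Y$ with $y_j\notin B(y_i)$ for $j\ne i$. For $i=1,\ldots,\zeta$ in turn, choose an induced copy $L_i$ of $T_r$ with root $y_i$ whose other vertices avoid
$$Y\cup U_i\cup N_G(U_i)\cup\bigcup_{j>i}B_j(y_j).$$
Here $U_i$ consists of $U$, $v$, the vertices $y_j$ with $j\ne i$, and the vertices of $L_1,\ldots,L_{i-1}$. This is possible because $U_i\cap B_i(y_i)=\emptyset$. These trees and $v$ contain the required copy of $T_{r+1}$.

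So it suffices to find a small set meeting every bad set. The empty set is not bad if $c^*$ is large, and so it is enough to show that every family of disjoint bad sets is small. Let $q=b(c_0+1)$. If such a family exceeds a suitable small bound, then $b$ applications of \ref{basic}(a) give $qt^a+2^qt$ disjoint bad sets whose union $C$ is a union of $b$ stable sets. Remove from $Z$ the corresponding sets $Z_U$, whose union is small. Each remaining vertex has neighbours in all but at most $t^a$ of our bad sets. Thus every remaining $q$-clique is dominated by at least $2^qt$ of them, and so some $c_0+1$ of its vertices have $t$ common neighbours in $C$.

By \ref{basic}(b), only a small number of subsets of $C$ arise as the set of common neighbours in $C$ of $c_0+1$ vertices. For each such subset of size at least $t$, take a digraph witnessing that $\gamma\le c_0$ on its common neighbourhood. The union of these digraphs shows that $\gamma(Z)$ is bounded, which is false if $c^*$ is large. This proves (2).

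\medskip
Let $X'$ be the set of vertices of $X$ that are not $(r+1,b,c)$-robust. By (1) and (2), $\gamma$ is bounded on those subsets of $X'$ that span no arc of the digraph defined by $B$. By \ref{indep}, $\gamma(X')$ is bounded. Since $\gamma(V(G)\setminus X)$ is bounded too, the induction is complete. This proves \ref{local}.~\bbox

We deduce \ref{cliques}, in the following form:

\begin{thm}\label{cliques2}
Good graphs have $\gamma$ bounded.
\end{thm}
\Proof
Suppose that $\mathrm P(s)$ holds, and that $\mathrm P(s-1)$ fails for $G$ and $D$. It also fails for all induced parts of $G$, so by \ref{local} we may assume that $\gamma$ is bounded on the neighbourhoods of $G$. Apply \ref{metric}. By (i), every large clique of $H$ contains a clique of $H^\circ$ of proportional size, and so $\gamma(H^\circ)$ is unbounded.

Apply \ref{cover} to $H^\circ$. Each cluster $X$ has $\rho$-diameter at most $D_0r$; let $W$ be as in (ii). By (ii) and (iii), $\gamma(H^\circ[X\setminus N_G(W)])$ is bounded, uniformly over the clusters. Also $\gamma(N_G(W))$ is bounded, because each clique in $N_G(W)$ has a fixed proportion of its vertices in $N_G(w)$ for some $w$ in the small set $\supp W$. Thus $\gamma(H^\circ[X])$ is bounded. Taking the union of the witnessing digraphs over all clusters, we see from the second and fourth bullets of \ref{cover} that $\gamma(H^\circ)$ is bounded, a contradiction. Hence $\mathrm P(0)$ holds. This proves \ref{cliques2}.~\bbox

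\section{Producing labels}

The remaining sections are in the second setting, so ``small'' means bounded. We prove \ref{GS} by induction on $\kappa$. Thus we may assume that $\kappa\ge2$, and that neighbourhoods have bounded chromatic number.

A kind of configuration is {\em persistent} in a sequence if the vertex sets containing no such configuration have bounded chromatic number. Persistence is inherited by induced parts. If a kind of configuration is not persistent, then some induced part contains none.

A {\em labelling} of a sequence consists of a constant $K$, proper colourings $\lambda_1,\ldots,\lambda_K$ by arbitrarily many {\em labels}, and lists $L(v)$ of at most $K$ labels, such that for every ordered pair $(u,v)$ of adjacent vertices, some $\lambda_i(v)$ belongs to $L(u)$. We call $\lambda_1(v),\ldots,\lambda_K(v)$ the {\em own labels} of $v$. A {\em bounded map} assigns a bounded set to each label. Maps and lists are applied to sets by taking unions.

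\begin{thm}\label{labels}
Under the hypotheses of \ref{metric}, there are a $D$-part $H$ of $G$, a labelling of $H$, and a bounded map $W$ from labels to subsets of $V(G)$, such that:
\begin{itemize}
\item[(a)] edges $xy$ with $y\in N_G(W(\lambda_i(x)))$ for all $i$ are persistent in $H$;
\item[(b)] if $\lambda_i(x)=\lambda_i(x')$, and $u,u'$ are $G$-adjacent vertices within $H$-distance $D/3$ of $x,x'$ respectively, then $u,u'$ are $H$-adjacent.
\end{itemize}
\end{thm}
\Proof
Let $H,\rho,\psi,r$ be as in \ref{metric}.

\claim{1}{Some $D$-part $H^*$ of $H$ has a labelling, except that the colourings need not be proper, in which any two vertices sharing an own label have $H^*$-distance at most $D_0$ and $\rho$-distance at most $D_0r$.}

\noindent
If $\chi(H^\circ)$ is unbounded, let $H^*$ be a part consisting of terms of $H^\circ$. Apply \ref{cover}, and let the clusters containing $v$ be both its list and its own labels, with repetition if necessary.

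Otherwise $H$ has an induced part $H^*$ with no short edges and no isolated vertices. Define a graph $J$ as follows. Its vertices are the pairs $(v,C)$, where $C$ is a class of the relation $\rho\le r$ on $N_{H^*}(v)$; and $(u,C),(v,C')$ are adjacent if $v\in C$ and $u\in C'$. The ends of a walk of length $2j$ in $J$ project to vertices at $\rho$-distance at most $jr$. In particular $J$ is triangle-free.

We claim that $J$ is $T_h$-free. Take an induced copy, and let $(u,C),(v,C')$ be distinct vertices of it. Let $u^+,v^+$ be the projections of their respective neighbours on the path between them. If this path has even length, then $u,v$ are nonadjacent, by (i) and the absence of short edges. They are also distinct, for otherwise (i) would put $u^+,v^+$ in the same class, giving $C=C'$. If the path has odd length, then $\rho(u^+,v),\rho(u,v^+)\le Dr$. So $u\ne v$, since $uu^+$ is not short; and if $u,v$ are adjacent, then (i) gives $v\in C$ and $u\in C'$. Thus the copy projects to an induced copy of $T_h$ in $H^*$, which is impossible.

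Apply \ref{cover} to $J$, and split each cluster in two, by the parity of the distance from one of its vertices. These halves are the labels. The own labels of $v$ are the halves that contain some $(v,C)$, and $L(v)$ consists of both halves of each cluster that contains some $(v,C)$. Two vertices in the same half are joined by an even walk of length at most $2D_0$. This proves (1).

\medskip
For each label $\beta$, let $X_\beta$ be the set of vertices with $\beta$ as an own label, and let $W(\beta)$ be the support of the weighting given by (ii) for $X_\beta$. By (ii) and (iii), $X_\beta\setminus N_G(W(\beta))$ has bounded chromatic number in $H^*$, uniformly in $\beta$. Hence so does $X_\beta$. Colour each $H^*[X_\beta]$ with boundedly many colours, and pass to an induced part in which, for each $i$, the colour of $v$ in $X_{\lambda_i(v)}$ does not depend on $v$. Now the colourings $\lambda_i$ are proper.

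For each $x$, the gauge $\psi$ is bounded on the set of neighbours $y$ that fail the condition in (a). So (a) follows from (iii). Finally, (b) follows from (1), since $H^*$ is $D$-faithful in $G$. This proves \ref{labels}.~\bbox

Next we select colourings that carry as little information as possible.

\begin{thm}\label{RK}
Every labelled sequence has an induced part $H$, a nonempty set $I\subseteq\{1,\ldots,K\}$ and a bounded map $\Lambda_0$, with the following property. For every bounded map $\Lambda$ from labels to sets of labels, every induced part of $H$ has an induced part in which
$$i\in I\text{ and }\lambda_j(z)\in\Lambda(\lambda_i(x))\quad\Longrightarrow\quad j\in I\text{ and }\lambda_i(x)\in\Lambda_0(\lambda_j(z)),$$
for all $i,j$ and all vertices $x,z$, not necessarily distinct.
\end{thm}
\Proof
Write $i\to j$ if, for some bounded map $\Lambda$, pairs $x,z$ with $\lambda_j(z)\in\Lambda(\lambda_i(x))$ are persistent. This relation is reflexive. It is also transitive, by composing maps: in any vertex set, the vertices $z$ with no such partner $x$ in the set induce a subgraph of bounded chromatic number. Choose an induced part $H$ that maximizes the number of pairs $i\to j$; then all its induced parts have the same relation. Let $\Lambda_0$ be a union of maps witnessing these pairs. Let $I$ be an equivalence class of the preorder with no arrow leaving it.

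Given $\Lambda$ and an induced part, first pass to an induced part with no pair $x,z$ as above for any $i\not\to j$. Colour the labels with boundedly many colours so that each $\beta$ differs in colour from all other members of $\Lambda_0(\Lambda(\beta))$. Pass to an induced part $H'$ in which the colour of $\lambda_i(v)$ depends only on $i$. For all $i,j\in I$, delete the vertices $z$ for which no $x'\in V(H')$ has $\lambda_i(x')\in\Lambda_0(\lambda_j(z))$. These have bounded chromatic number, since $j\to i$.

Now suppose that $i\in I$ and $\lambda_j(z)\in\Lambda(\lambda_i(x))$. Then $i\to j$, so $j\in I$. Choose $x'$ as above. Then $\lambda_i(x')$ belongs to $\Lambda_0(\Lambda(\lambda_i(x)))$ and has the colour of $\lambda_i(x)$, so it equals $\lambda_i(x)$. This proves \ref{RK}.~\bbox

\begin{thm}\label{escape}
Every labelled sequence has an induced part $H$ and a colouring $b\in\{\lambda_1,\ldots,\lambda_K\}$ with the following property. For every induced part $H'$ of $H$, and every bounded map $B$ from labels to subsets of $V(H')$, some induced part of $H'$ has no vertices $x,z$ with $z\in N_H(B(b(x)))$.
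\end{thm}
\Proof
Let $H,I,\Lambda_0$ be as in \ref{RK}. In this proof all parts are induced.

\claim{1}{Let $i\in I$. Every part of $H$ has a part $H'$ such that, for every bounded map $B$ into $V(H')$, the vertices $y\in V(H')$ with a neighbour in $B(\lambda_i(y))$ induce a subgraph of bounded chromatic number.}

\noindent
Suppose that this fails for a part $F$, and write $b=\lambda_i$. We obtain a contradiction by proving the following for $r=1,\ldots,h$. For every part of $F$ and every bounded map $\Lambda$, some term of that part contains an induced copy of $T_r$, with root $w$ say, in which no non-root vertex has an own label in $\Lambda(b(w))$.

Given the part and $\Lambda$, colour the labels as in the proof of \ref{RK}. Since $b$ is proper, we obtain a part $F_1$ in which $b(y)\notin\Lambda_0(\Lambda(b(w)))$ for all adjacent $w,y$. By supposition there are a bounded map $B$ into $V(F_1)$, and a part $F_2$ of $F_1$ in which every vertex $y$ has a neighbour in $B(b(y))$. Put
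$$\Lambda_1(\beta)=\bigcup_{w\in B(\beta)}\big(\Lambda(b(w))\cup L(w)\big),$$
and let $F_3$ be a part of $F_2$ satisfying \ref{RK} for $\Lambda_1$. Let $y\in V(F_3)$ be adjacent to $w\in B(b(y))$. Then $y$ has no own label in $\Lambda(b(w))$, for otherwise \ref{RK} with $x=z=y$ would give $b(y)\in\Lambda_0(\Lambda(b(w)))$. This settles the case $r=1$.

Let $r>1$. For $w\in B(\beta)$, let $\mathcal L(\beta,w)$ consist of the induced copies of $T_{r-1}$ in $F_3$ whose root $y$ is adjacent to $w$ and has $b(y)=\beta$, and whose other vertices have no own label in $\Lambda_1(\beta)$. These other vertices are nonadjacent to $w$, since $L(w)\subseteq\Lambda_1(\beta)$. If $\zeta$ members are pairwise anticomplete, then adding $w$ gives the required tree.

Otherwise, \ref{limb} gives a bounded map $B'$ such that each member of each $\mathcal L(\beta,w)$ has a non-root vertex with a neighbour in $B'(\beta)$. That vertex has an own label in $L(B'(\beta))$. But the inductive hypothesis, applied to $F_3$ and the map $\beta\mapsto\Lambda_1(\beta)\cup L(B'(\beta))$, gives a member of some $\mathcal L(\beta,w)$ with no such vertex. This proves (1).

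\medskip
Apply (1) for each $i\in I$ in turn, and rename the resulting part $H$. Let $b=\lambda_i$ for some $i\in I$. Given $H'$ and $B$, pass to a part satisfying \ref{RK} for the map $\beta\mapsto L(B(\beta))$. If $z$ has a neighbour in $B(b(x))$, then $\lambda_j(z)\in L(B(b(x)))$ for some $j$. Hence $j\in I$, and $z$ has a neighbour in $B(\Lambda_0(\lambda_j(z)))$. By (1), the set of all such $z$ has bounded chromatic number, and we delete it. This proves \ref{escape}.~\bbox

\section{Growing a tree}

We will use \ref{escape} to avoid edges between different branches of a tree. A second labelling, fixed throughout, will deal with edges from the root to its distant descendants.

\begin{thm}\label{grow}
For every $\kappa$, the $T_h$-free graphs with clique number at most $\kappa$ have bounded chromatic number.
\end{thm}
\Proof
Suppose that $\mathrm P(s)$ holds, and that $\mathrm P(s-1)$ fails for some sequence and some $D_1$. By \ref{labels}, that sequence has a $D_1$-part $G$ with a labelling $K,\lambda_1,\ldots,\lambda_K,L$. Fix
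$$D\ge\max\big(D_1,\ 3+3h(K^2+1)\big);$$
from now on ``part'' means $D$-part.

No part $F$ of $G$ can $(s-1)$-trap one of its own parts. So by \ref{labels} and \ref{escape}, each such $F$ has a {\em source}. By this we mean a part $H$ of $F$, a function $b$ on $V(H)$ and a bounded map $W$ into $V(F)$, such that
\begin{itemize}
\item edges $xy$ with $y\in N_F(W(b(x)))$ are persistent in $H$;
\item \ref{labels}(b) holds for $F,H,b$; and
\item $H,b$ satisfy the conclusion of \ref{escape}.
\end{itemize}

Fix a linear order of the labels of $G$. A {\em sign} chooses, for each $i\le K$, either this order or its reverse, denoted by $<_i$. Given a sign, write $u\prec v$ if $\lambda_i(u)<_i\lambda_i(v)$ for all $i$. Since the colourings are proper, each ordered edge $uv$ satisfies $u\prec v$ for some sign. A source {\em has} a given sign if the edges $xy$ for which $y$ has an $F$-neighbour $w\in W(b(x))$ with $w\prec y$ are persistent. After passing to an induced part of $H$, every source has some sign.

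There are a sign and a part $G^*$ of $G$, such that every part of $G^*$ has a part with a source of that sign. For otherwise we could eliminate the signs one at a time, and reach a part with no source. Fix this sign and $G^*$. A rooted tree is {\em increasing} if $u\prec v$ whenever $v$ is a child of $u$.

\claim{1}{For $1\le r\le h$, every part of $G^*$ has a term containing an increasing induced copy of $T_r$.}

\noindent
By faithfulness, we may replace the given part by a part $F$ of it that has a source $H,b,W$ of our sign. This gives an increasing edge, so (1) holds for $r=1$. We assume it for some $r<h$, and prove it for $r+1$.

For vertices $w,y$, let $\iota(w,y)$ be the number of pairs $(i,\beta)$ with $\beta\in L(w)$ and $\beta\le_i\lambda_i(y)$. Thus $\iota(w,y)\le K^2$. If $y\prec z$ and $z$ is adjacent to $w$, then $\iota(w,z)>\iota(w,y)$, because some $\lambda_i(z)$ belongs to $L(w)$.

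Call $(x,w,y)$ an {\em $e$-triple} if
\begin{itemize}
\item $x,y\in V(H)$ have $H$-distance at most $1+eh$;
\item $w\in W(b(x))$ is $F$-adjacent to $y$; and
\item $w\prec y$ and $\iota(w,y)\ge e$.
\end{itemize}
A set {\em contains} the triple if it contains $x$ and $y$. The $0$-triples are persistent in $H$. Choose $e\le K^2$ maximum such that $e$-triples are persistent in some induced part of $H$. That part has an induced part $H_1$ containing no $(e+1)$-triple.

For $w\in W(\beta)$, let $\mathcal L(\beta,w)$ consist of the increasing induced copies of $T_r$ in $H_1$ whose root $y$ lies in an $e$-triple $(x,w,y)$ with $x\in V(H_1)$ and $b(x)=\beta$. No non-root vertex $z$ of such a copy is $F$-adjacent to $w$, since otherwise $(x,w,z)$ would be an $(e+1)$-triple. If $\zeta$ members of $\mathcal L(\beta,w)$ are pairwise anticomplete in $H$, then they are pairwise anticomplete in $F$, by \ref{labels}(b) and the choice of $D$. Together with $w$ they then form an increasing induced copy of $T_{r+1}$ in $F$, as required.

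So suppose that this never happens. By \ref{limb}, there is a bounded map $B$ into $V(H_1)$ such that each member of each $\mathcal L(\beta,w)$ meets $N_H(B(\beta))$. By \ref{escape}, $H_1$ has an induced part $H_2$ with no vertices $x,z$ such that $z\in N_H(B(b(x)))$. Delete from $H_2$ every vertex $y$ that lies in no $e$-triple $(x,w,y)$ with $x\in V(H_2)$. By persistence, the deleted set has bounded chromatic number. So by the inductive hypothesis, some term of what remains contains an increasing induced copy of $T_r$. This copy belongs to $\mathcal L(b(x),w)$ for some $x\in V(H_2)$ and some $w$, and yet it does not meet $N_H(B(b(x)))$, a contradiction. This proves (1).

\medskip
Taking $r=h$ in (1) contradicts that $G^*$ is $T_h$-free. Hence $\mathrm P(s)$ implies $\mathrm P(s-1)$, and so $\mathrm P(0)$ holds. This proves \ref{grow}.~\bbox

Finally we deduce \ref{main}, which we restate:

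\begin{thm}\label{main2}
For every forest $H$ and integer $d\ge1$ there exists $c$ such that for all $t\ge1$, every $H$-free graph $G$ with no $K_d(t)$ subgraph satisfies $\chi(G)\le(2t)^c$.
\end{thm}
\Proof
Choose $\zeta,h$ such that $H$ is an induced subgraph of $T_h$. Then $G$ is good, with $2t$ in place of $t$. By \ref{cliques2} there is a constant $\kappa$, depending only on $H$ and $d$, such that $V(G)$ can be partitioned into $2(2t)^\kappa+1$ sets, each with clique number at most $\kappa$. By \ref{grow}, each of these sets has chromatic number at most a constant $C$, again depending only on $H$ and $d$. Thus $\chi(G)\le C(2(2t)^\kappa+1)$. This proves \ref{main2}.~\bbox

\begin{thebibliography}{99}
\bibitem{alon} N. Alon, G. Brightwell, H. A. Kierstead, A. V. Kostochka and P. Winkler, ``Dominating sets in $k$-majority tournaments'', {\em J. Combin. Theory Ser. B} {\bf 96} (2006), 374--387.
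\bibitem{AP} B. Awerbuch and D. Peleg, ``Sparse partitions'', {\em Proc. 31st FOCS} (1990), 503--513.
\bibitem{BB} M. Bierbaumer and M. Buci\'c, ``Polylogarithmic bound for the Gy\'arf\'as-Sumner conjecture'', {\tt arXiv:2611.06699}.
\bibitem{GKS} M. Grohe, S. Kreutzer and S. Siebertz, ``Deciding first-order properties of nowhere dense graphs'', {\em J. ACM} {\bf 64} (2017), article 17.
\bibitem{gyarfas} A. Gy\'arf\'as, ``On Ramsey covering-numbers'', in {\em Infinite and Finite Sets}, Colloq. Math. Soc. J\'anos Bolyai {\bf 10} (1975), 801--816.
\bibitem{KP} H. A. Kierstead and S. G. Penrice, ``Radius two trees specify $\chi$-bounded classes'', {\em J. Graph Theory} {\bf 18} (1994), 119--129.
\bibitem{poly8} T. Nguyen, A. Scott and P. Seymour, ``Polynomial bounds for chromatic number. VIII. Excluding a path and a complete multipartite graph'', {\em J. Graph Theory} {\bf 107} (2024).
\bibitem{nearlinear} T. Nguyen, A. Scott and P. Seymour, ``Trees and near-linear stable sets'', {\tt arXiv:2409.09397}.
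\bibitem{scott} A. Scott, ``Induced trees in graphs of large chromatic number'', {\em J. Graph Theory} {\bf 24} (1997), 297--311.
\bibitem{survey} A. Scott and P. Seymour, ``A survey of $\chi$-boundedness'', {\em J. Graph Theory} {\bf 95} (2020), 473--504.
\bibitem{poly5} A. Scott and P. Seymour, ``Polynomial bounds for chromatic number. V. Excluding a tree of radius two and a complete multipartite graph'', {\em J. Combin. Theory Ser. B} {\bf 164} (2024).
\bibitem{poly1} A. Scott, P. Seymour and S. Spirkl, ``Polynomial bounds for chromatic number. I. Excluding a biclique and an induced tree'', {\em J. Graph Theory} {\bf 102} (2023), {\tt arXiv:2104.07927}.
\bibitem{sumner} D. P. Sumner, ``Subtrees of a graph and chromatic number'', in {\em The Theory and Applications of Graphs}, Wiley (1981), 557--576.
\bibitem{VC} V. N. Vapnik and A. Ya. Chervonenkis, ``On the uniform convergence of relative frequencies of events to their probabilities'', {\em Theory Probab. Appl.} {\bf 16} (1971), 264--280.
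\bibitem{VV} N. Vereshchagin and P. Vit\'anyi, ``Kolmogorov's structure functions and model selection'', {\em IEEE Trans. Inform. Theory} {\bf 50} (2004), 3265--3290.
\end{thebibliography}
\end{document}
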